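\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\J}{\mathbb J}
\newcommand{\ep}{\varepsilon}
\newcommand{\nab}{\nabla}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Coulomb-type flows without well-prepared data]{Mean Field Limit for Coulomb-Type Flows without Well-Prepared Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove mean-field convergence for gradient and mixed flows with Coulomb or super-Coulombic interaction $|x|^{-s}$ in $\R^d$, with no hypothesis on the initial energy or on the distances between the points. For $s<1$, weak convergence of the initial empirical measures suffices. For $1\le s<d$ it does not, but it is enough to add an upper bound on the density at one mesoscopic scale, and we find the sharp scale. For the planar logarithmic interaction, including the point vortex system, we prove a Dobrushin-type estimate valid for every initial configuration and every bounded solution. The proofs use a transport cost whose gradient is an exact dilation on clusters of points.
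\end{abstract}
\maketitle

\section{Introduction}

A large system of particles in mean-field interaction should be described by a nonlinear transport equation. For Lipschitz forces, this holds as soon as the initial empirical measures converge \cite{dob}. For Coulomb and Riesz forces in dimension two and higher, the known theorems ask for more. The initial configurations must be \emph{well prepared}, which usually means that their energy converges as well. This paper examines how much of that requirement is needed.

Section \ref{s11} presents the equations and the earlier work, and Section \ref{s12} the results. We discuss the hypotheses in Section \ref{s13} and the ideas of the proof in Section \ref{s14}.

\subsection{Problem and background}\label{s11}
Let $g(x)=\frac1s|x|^{-s}$ if $0<s<d$, and $g(x)=-\log|x|$ if $s=0$. The Coulomb case is $s=d-2$. We consider
\begin{equation}\label{ode}
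\dot x_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad K(x)=-\M\nab g(x)=\frac{\M x}{|x|^{s+2}},\qquad \M=aI+\J,
\end{equation}
where $a\ge0$ and $\J$ is antisymmetric. The flow is \emph{conservative} if $a=0$, and \emph{dissipative} (gradient or mixed) if $a>0$. The initial points are always distinct. Since the energy does not increase, there are no collisions and the solution $X_N^t=(x_1^t,\dots,x_N^t)$ is global. The empirical measure $\mu_N^t=\frac1N\sum_i\delta_{x_i^t}$ is expected to approach a solution of
\begin{equation}\label{pde}
\partial_t\mu+\dv(u\mu)=0,\qquad u=K*\mu .
\end{equation}
By a \emph{bounded solution} we mean a weakly continuous curve of uniformly bounded probability densities such that, for $\varphi\in C_c^\infty$,
\begin{equation}\label{weak}
\frac d{dt}\int\varphi\,d\mu^t=\frac12\iint_{\triangle^c}(\nab\varphi(x)-\nab\varphi(y))\cdot K(x-y)\,d\mu^t(x)\,d\mu^t(y).
\end{equation}
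Here $\triangle$ is the diagonal. The measure $\mu_N^t$ satisfies the same identity. The modulated energy is
\[
F_N(X_N,\mu)=\iint_{\triangle^c}g(x-y)\,d(\mu_N-\mu)(x)\,d(\mu_N-\mu)(y).
\]
Following \cite{du}, Serfaty \cite[Theorem 1]{ser} proved that if $\max(d-2,0)\le s<d$ and $\mu$ is regular enough, with $u$ Lipschitz in particular, then
\[
F_N(X_N^t,\mu^t)\le e^{Ct}\big(F_N(X_N^0,\mu^0)+CN^{-\beta}\big)\quad\text{for some }\beta>0 .
\]
This gives convergence provided $F_N(X_N^0,\mu^0)\to0$. The other results closest to ours are the following.
\begin{itemize}
\item The theorem was extended to $0\le s<d$ in \cite{nrs}. The optimal error $N^{s/d-1}$ (with a logarithm if $s=0$) was obtained in \cite{rs,hrs1}.
\item Rosenzweig allowed merely bounded densities for point vortices \cite{ros1}, and for short times for conservative Coulomb flows in higher dimension \cite{ros2}. Critical Sobolev regularity is treated in \cite{hrs2}. Jiang, Qiao, Wu and Zhang \cite{jqwz} reached log-Lipschitz velocities for gradient flows, assuming also that an initial Wasserstein distance is small. All the results so far require $F_N(X_N^0,\mu^0)\to0$.
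\item Schochet \cite{sch} showed that point vortices of bounded energy converge along subsequences to weak solutions. Hauray \cite{hau} treated $s<d-2$ under a condition on the minimal distance.
\item Nguyen and Serfaty \cite{ns} use no energy and allow much more general forces. They need a smooth limit, and data approximating $\mu^0$ at the optimal rate down to the scale $N^{-1/d}$. For Coulomb forces with $d\ge3$ and for more singular ones, they also need separated points and short times.
\item For gradient flows in dimension one, convexity removes the need for any preparation \cite{cfp,bo}.
\end{itemize}

\subsection{Main results}\label{s12}
On the limit we assume only that $u$ is log-Lipschitz:
\begin{equation}\label{LL}
|u^t(x)-u^t(y)|\le A|x-y|\Big(1+\log_+\frac1{|x-y|}\Big)\qquad\text{for }t\in[0,T].
\end{equation}
For $s\ge d-1$ the convolution defining $u$ is distributional. Under \eqref{LL}, $u$ is bounded, and mollifying $K$ shows that \eqref{weak} is equivalent to \eqref{pde}.

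On the initial configuration we assume a density bound at a single scale $\ell\in[N^{-1/d},1]$:
\begin{equation}\label{meso}
\mu_N^0(B(x,\ell))\le M\ell^d\qquad\text{for all }x\in\R^d .
\end{equation}
The points may be arranged in any way below the scale $\ell$, so the energy may be arbitrarily large. The error term will be
\begin{equation}\label{omega}
\omega_N(\ell)=\ell^{d-s}\Big(1+\int_{1/(N\ell^d)}^1r^{-s}\,dr+\int_1^{1/\ell}r^{d-s-3}\,dr\Big).
\end{equation}
It tends to $0$ when $\ell=o(\ell_N)$, where
\begin{equation}\label{ellN}
\ell_N=\begin{cases}1&\text{if }s<1,\\ (\log N)^{-\frac1{d-1}}&\text{if }s=1,\\ N^{-\frac{s-1}{s(d-1)}}&\text{if }1<s<d.\end{cases}
\end{equation}
Note that $\ell_N\gg N^{-1/d}$ for every $s<d$. Finally, for $s>0$ write $g(x)=c_s\int_0^\infty e^{-|x|^2/r^2}r^{-s-1}dr$, and define the energy above the scale $\ell$ by
\[
g_\ell(x)=c_s\int_\ell^\infty e^{-|x|^2/r^2}\frac{dr}{r^{s+1}},\qquad G_\ell(f)=\iint g_\ell(x-y)\,df(x)\,df(y).
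\]

\begin{theo}\label{th1}
Let $\max(d-2,0)\le s<d$ and $s>0$. Let $\mu$ be a bounded solution on $[0,T]$ satisfying \eqref{LL}. There is $\theta\in(0,1]$, with $\theta=1$ if the fields $u^t$ are uniformly Lipschitz, such that the following holds for $0<t\le T$, with $\Phi(y)=y+y^\theta$.

{\rm(i)} If $a>0$ and \eqref{meso} holds, then
\begin{equation}\label{main}
F_N(X_N^t,\mu^t)\le C\,\Phi\Big(G_\ell(\mu_N^0-\mu^0)+\omega_N(\ell)+\frac{\ell^2}t\Big).
\end{equation}

{\rm(ii)} For every $a\ge0$ and every initial configuration,
\[
F_N(X_N^t,\mu^t)\le C\,\Phi\big(F_N(X_N^0,\mu^0)+C_0N^{\frac sd-1}\big).
\]
The constants depend only on $d,s,\M,T$, on the bounds assumed on $\mu$ and $u$, and in {\rm(i)} on $M$.
\end{theo}

Part (i) is the main statement. Its right-hand side does not involve the initial energy. Part (ii) is known for Lipschitz $u$ \cite{rs}. For log-Lipschitz $u$ it extends the energy bound of \cite{jqwz} to conservative and mixed flows, with no Wasserstein hypothesis.

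\begin{coro}\label{cor}
In the setting of Theorem \ref{th1}, let $a>0$ and $\mu_N^0\wto\mu^0$. If $s\ge1$, assume also that \eqref{meso} holds with $M$ fixed and $\ell=o(\ell_N)$. Then $F_N(X_N^t,\mu^t)\to0$ and $\mu_N^t\wto\mu^t$ for every $t\in(0,T]$.
\end{coro}

In the planar logarithmic case we need neither preparation nor dissipation.

\begin{theo}\label{th2}
Let $d=2$, $s=0$ and $a\ge0$. Let $\mu$ be any bounded solution on $[0,T]$. If $\mu_N^0\wto\mu^0$, then $\mu_N^t\wto\mu^t$ for all $t\in[0,T]$. If $\mu^0$ has a finite second moment, then for every $N$ and every initial configuration,
\[
W_2(\mu_N^t,\mu^t)\le C\,\Phi\big(W_2(\mu_N^0,\mu^0)\big),
\]
where $W_2$ is the Wasserstein distance, and $C$ and $\Phi$ are as in Theorem \ref{th1}. In particular, the estimate is linear when $u$ is Lipschitz.
\end{theo}

One might hope that weak convergence suffices for all $s$. This is false: both the threshold $s=1$ and the scale $\ell_N$ are sharp.

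\begin{theo}\label{th3}
Let $d\ge2$, $1\le s<d$ and $a>0$. There are a probability density $\mu^0\in C_c^\infty$ and a constant $M$ with the following property. For every $\delta>0$ there is a sequence of initial configurations, with $N\to\infty$, such that
\begin{itemize}
\item $\mu_N^0\wto\mu^0$, the energies $N^{-2}\sum_{i\neq j}g(x_i^0-x_j^0)$ are bounded, and \eqref{meso} holds with $\ell\le\delta\ell_N$;
\item for no $T>0$ does a subsequence of $\mu_N^t$ converge, for all $t\in[0,T]$, to a bounded solution.
\end{itemize}
\end{theo}

Chaos in the sense of Kac is equivalent to convergence in probability of the empirical measures. Thus the dissipative flows above propagate chaos for arbitrary chaotic initial laws without collisions when $s<1$. Symmetrizing the configurations of Theorem \ref{th3} shows that they do not when $s\ge1$, a range that includes the Coulomb flow in $\R^3$.

\subsection{Comments on the assumptions}\label{s13}
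In the Coulomb case \eqref{LL} follows from the boundedness of $\mu$. Global bounded solutions exist for bounded data; see \cite{yud} for the Euler equation and \cite{sv} for the gradient flow. For $s>d-2$, \eqref{LL} remains an assumption. For the gradient flow with smooth data it holds locally in time \cite{cj}, so the failure in Theorem \ref{th3} is not caused by an irregular limit.

Let $\delta_N$ be the bounded-Lipschitz distance between $\mu_N^0$ and $\mu^0$. Testing against a cutoff gives $\mu_N^0(B(x,\ell))\le C(\ell^d+\delta_N/\ell)$. Hence
\begin{equation}\label{auto}
\text{\eqref{meso} holds with }\ \ell=\max\big(\delta_N^{1/(d+1)},N^{-1/d}\big)
\end{equation}
as soon as $\delta_N\le1$, with $M$ independent of $N$. For the Coulomb flow in $\R^3$, it is therefore enough that $\delta_N=o((\log N)^{-2})$.

If $W_\infty(\mu_N^0,\mu^0)\le\ell$, then \eqref{meso} holds and $G_\ell(\mu_N^0-\mu^0)\le C\omega_N(\ell)$, by Lemma \ref{trunc}. Take $\ell$ of order $N^{-1/d}$, $s>d-2$ and $u$ Lipschitz. Then \eqref{main} gives the optimal rate $N^{s/d-1}$ for $t\ge N^{-(s+2-d)/d}$, however close the points are initially. For $s=d-2>0$ we lose a factor $\log N$.

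For $s\ge1$, neither of the hypotheses of Corollary \ref{cor} and $F_N(X_N^0,\mu^0)\to0$ implies the other. We do not settle whether well-preparedness can be dropped for conservative flows with $s>0$. We also omit the additional regular force allowed in \cite{ser}. The range $0<s<d-2$ is discussed in Remark \ref{sub}.

\subsection{The method}\label{s14}
We show that a dissipative flow becomes well prepared before it has moved appreciably. Let
\[
E_\ell(t)=\iint_{0<|x-y|\le\ell}|x-y|^{-s}\,d\mu_N^t(x)\,d\mu_N^t(y).
\]
The key estimate does not involve the limiting equation.

\begin{prop}\label{key}
Let $0<s<d$ and $a>0$, and assume \eqref{meso}. There are $c,C>0$, depending only on $d,s,\M,M$, such that with $t_*=c\ell^2/\omega_N(\ell)$,
\[
\sup_{t\le t_*}\sup_x\mu_N^t(B(x,\ell))\le C\ell^d,\qquad\int_0^{t_*}E_\ell(t)\,dt\le C\ell^2 .
\]
\end{prop}

For an isolated cluster this is the virial identity. The second moment grows at a rate proportional to the energy, so a cluster of size at most $\ell$ cannot keep a large energy for long. In general there are clusters at all scales, and they merge and split. We need one bounded function of the configuration whose gradient is Lipschitz and equals $x\mapsto \mathrm{const}\cdot(p-x)$ on every cluster, for some center $p$.

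We obtain it from a transport cost in which each point also pays the squared distance to the barycenter of the mass assigned to it. Such barycentric costs come from weak optimal transport \cite{grst}, and the Lipschitz property of their optimizers is due to Gozlan and Juillet \cite{gj}. What we add is a rigidity property. On any ball of radius $r$ and mass $\gg r\ell^{d-1}$, the gradient is \emph{exactly} of the above form. The only structures it misses therefore have at most the density of a curve carrying mass $\ell^{d-1}$ per unit length. The energy of such curves is the middle term of \eqref{omega}. They do occur, and Theorem \ref{th3} is proved by putting the points on circles.

In Section \ref{s2} we deduce Theorem \ref{th1} and Corollary \ref{cor} from Proposition \ref{key}, which is proved in Section \ref{s3}. Sections \ref{s4} and \ref{s5} contain the proofs of Theorems \ref{th2} and \ref{th3}.

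\section{Main proof}\label{s2}

Throughout, $\eta_\ep$ is a standard even mollifier supported in $B(0,\ep)$. We use the commutator estimate of \cite{ser} in the sharp form of \cite[Theorem 1.1]{rs}. Let $s$ be as in Theorem \ref{th1}, $\mu$ a bounded probability density, $v$ a Lipschitz field and $f=\mu_N-\mu$. Then
\begin{equation}\label{comm}
\Big|\iint_{\triangle^c}(v(x)-v(y))\cdot\nab g(x-y)\,df\,df\Big|\le C\|\nab v\|_{\infty}\big(F_N(X_N,\mu)+C_0N^{\frac sd-1}\big),
\end{equation}
where $C$ and $C_0$ depend only on $d$, $s$ and an upper bound for $\|\mu\|_\infty$. We take $C_0$ large enough that the last factor is positive.

\subsection{The truncated energy}
Truncating an average over scales is a device also used in \cite{hrs1}. The definition of $g_\ell$ gives
\begin{equation}\label{kern}
|\nab^kg_\ell(z)|\le C_k(\ell+|z|)^{-s-k},\qquad |g-g_\ell|+|z||\nab(g-g_\ell)|\le Ck_\ell,
\end{equation}
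where $k_\ell(z)=|z|^{-s}e^{-|z|^2/2\ell^2}$. We also record that, by \eqref{omega},
\begin{equation}\label{strain}
\int_\ell^\infty\min(1,r^d)\,r^{-s-3}dr\le C\,\frac{\omega_N(\ell)}{\ell^2}.
\end{equation}

\begin{lem}\label{trunc}
Let $0<s<d$ and $N^{-1/d}\le\ell\le1$. Let $\mu$ be a bounded probability density and $f=\mu_N-\mu$. Then
\begin{equation}\label{t1}
0\le G_\ell(f)\le F_N(X_N,\mu)+CN^{\frac sd-1}.
\end{equation}
If $\mu_N$ satisfies \eqref{meso}, then
\begin{gather}
\iint_{\triangle^c}k_\ell(x-y)\,d(\mu_N+\mu)^{\otimes2}\le C(E_\ell+\ell^{d-s}),\qquad F_N(X_N,\mu)\le G_\ell(f)+C(E_\ell+\ell^{d-s}),\label{t2}\\
\|\nab^2g_\ell*\mu_N\|_\infty+\|\nab^2g_\ell*\mu\|_\infty\le C\omega_N(\ell)/\ell^2 .\label{t3}
\end{gather}
If moreover $\mu_N\wto\mu$ with $M$ fixed, then $G_\ell(f)\to0$. Finally, $W_\infty(\mu_N,\mu)\le\ell$ implies $G_\ell(f)\le C\omega_N(\ell)$.
\end{lem}

\begin{proof}
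Gaussians are positive definite, so $G_\ell\ge0$ and $G_\ell$ is nonincreasing in $\ell$. We have
\begin{equation}\label{split}
F_N(X_N,\mu)=G_\ell(f)-\frac{g_\ell(0)}N+\iint_{\triangle^c}(g-g_\ell)(x-y)\,df\,df .
\end{equation}
Since $g-g_\ell\ge0$, the last integral is at least $-2\|\mu\|_\infty\|g-g_\ell\|_{L^1}\ge-C\ell^{d-s}$. Taking $\ell=N^{-1/d}$ and using monotonicity gives \eqref{t1}.

Under \eqref{meso}, a ball of radius $r\ge\ell$ has $(\mu_N+\mu)$-mass at most $C\min(1,r^d)$. With \eqref{kern}, \eqref{strain} and \eqref{split}, this gives \eqref{t2} and \eqref{t3}. It also gives $\iint e^{-|x-y|^2/r^2}df\,df\le C\min(1,r^d)$ for $r\ge\ell$. If $f\wto0$, this integral tends to $0$ for each $r$, so $G_\ell(f)\to0$ by dominated convergence.

For the last claim, take a coupling with $|x-y|\le\ell$. Then $G_\ell(f)$ is the average of
\[
g_\ell(x-x')-g_\ell(x-y')-g_\ell(y-x')+g_\ell(y-y')=O\big(\ell^2(\ell+|y-y'|)^{-s-2}\big),
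\]
and \eqref{strain} applies.
\end{proof}

\subsection{Log-Lipschitz velocities}
We first prove part (ii) of Theorem \ref{th1}, from any starting time. We mollify the solution, as in \cite{cet}, whereas \cite{hrs2,jqwz} mollify the vector field in the commutator.

\begin{lem}\label{stab}
In the setting of Theorem \ref{th1}, let $Y(t)=F_N(X_N^t,\mu^t)+C_0N^{s/d-1}$. Then $Y(t')\le C\Phi(Y(t))$ for $0\le t\le t'\le T$.
\end{lem}

\begin{proof}
Let $\ep\le1/e$ and $\beta=\frac12\min(1,d-s)$. Let $L=\log(1/\ep)$, or $L=1$ in the Lipschitz case. Put $\mu_\ep=\mu*\eta_\ep$ and $u_\ep=u*\eta_\ep=K*\mu_\ep$. Then
\[
\partial_t\mu_\ep+\dv(u_\ep\mu_\ep)=\dv R,\qquad R(x)=\int\eta_\ep(x-y)\,(u_\ep(x)-u(y))\,d\mu(y).
\]
By \eqref{LL}, $\|\nab u_\ep\|_\infty+\|\dv R\|_\infty\le CL$ and $\|R\|_{L^1\cap L^\infty}\le C\ep L$. Splitting $g=(g-g_\ep)+g_\ep$ and using \eqref{kern},
\[
\|g*\dv R\|_\infty\le CL\ep^{d-s}+C\ep L\Big(1+\int_0^1\frac{r^{d-1}dr}{(\ep+r)^{s+1}}\Big)\le C\ep^\beta .
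\]
In the same way $\|g*(\mu-\mu_\ep)\|_\infty\le C\ep^\beta$. So if $Y_\ep$ denotes $Y$ with $\mu$ replaced by $\mu_\ep$, then $|Y-Y_\ep|\le C\ep^\beta$.

Let $f=\mu_N-\mu_\ep$ and $e_i=\frac1N\sum_{j\ne i}\nab g(x_i-x_j)-\nab g*\mu_\ep(x_i)$, so that $\dot x_i=u_\ep(x_i)-\M e_i$. Differentiating and symmetrizing as in \cite[Lemma 2.1]{ser},
\[
Y_\ep'=-\frac{2a}N\sum_i|e_i|^2+\iint_{\triangle^c}(u_\ep(x)-u_\ep(y))\cdot\nab g(x-y)\,df\,df-2\int g*\dv R\,df .
\]
By \eqref{comm}, $Y_\ep'\le C_1LY_\ep+C\ep^\beta$. Hence
\[
Y(t')\le e^{C_1L(t'-t)}\big(Y(t)+C\ep^\beta\big).
\]
In the Lipschitz case, let $\ep\to0$. Otherwise take $\ep=\min(1/e,Y(t)^{1/\beta})$. For $t'-t\le\beta/(2C_1)$ this gives $Y(t')\le C(Y(t)+Y(t)^{1/2})$. Iterating $n=\lceil2C_1T/\beta\rceil$ times proves the lemma with $\theta=2^{-n}$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}(i)}
Let $\Lambda=\omega_N(\ell)/\ell^2$, $f=\mu_N^t-\mu^t$ and $G(t)=G_\ell(f)$. Let also $h=g_\ell*f$, $K_\ell=-\M\nab g_\ell$ and $v=K_\ell*\mu^t$. For $t\le\min(t_*,T)$, Proposition \ref{key} allows us to use \eqref{t2} and \eqref{t3}. In particular $\|\nab^2h\|_\infty+\|\nab v\|_\infty\le C\Lambda$.

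Apply \eqref{weak} to $\mu_N^t$ and $\mu^t$, and split $K=(K-K_\ell)+K_\ell$. Since $K_\ell*\mu_N=v-\M\nab h$,
\begin{align*}
G'={}&\iint_{\triangle^c}(\nab h(x)-\nab h(y))\cdot(K-K_\ell)(x-y)\,d(\mu_N^{\otimes2}-\mu^{\otimes2})\\
&-2a\int|\nab h|^2d\mu_N+\iint(v(x)-v(y))\cdot\nab g_\ell(x-y)\,df\,df .
\end{align*}
By \eqref{kern} and \eqref{t2}, the first term is at most $C\Lambda(E_\ell+\ell^{d-s})$. The same bound holds for the error made by replacing $g_\ell$ with $g$ in the last term. We then apply \eqref{comm}, \eqref{t2} and $N^{s/d-1}\le\ell^{d-s}$ to obtain
\[
G'\le C\Lambda\,(G+E_\ell+\ell^{d-s}).
\]
Now $\Lambda t_*=c$ and $\Lambda\int_0^{t_*}E_\ell\le C\omega_N(\ell)$. Gronwall's lemma gives $G\le C(G(0)+\omega_N(\ell))$ on $[0,\min(t_*,T)]$.

Given $t\in(0,T]$, Proposition \ref{key} provides $t_0\le\min(t,t_*)$ such that
\[
E_\ell(t_0)\le\frac{C\ell^2}{\min(t,t_*)}\le C\Big(\frac{\ell^2}t+\omega_N(\ell)\Big).
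\]
By \eqref{t2}, $Y(t_0)\le C(G(0)+\omega_N(\ell)+\ell^2/t)$. Lemma \ref{stab} on $[t_0,t]$ gives \eqref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
If $s<1$, \eqref{auto} provides a scale $\ell=o(1)=o(\ell_N)$. In all cases $\omega_N(\ell)\to0$, and $G_\ell(\mu_N^0-\mu^0)\to0$ by Lemma \ref{trunc}. Then \eqref{main} and \eqref{t1} give $F_N(X_N^t,\mu^t)\to0$ and $G_1(\mu_N^t-\mu^t)\to0$. The Fourier transform of $g_1$ is bounded below on compact sets, so the latter implies $\mu_N^t\wto\mu^t$.
\end{proof}

\begin{remark}\label{sub}
Let $0<s<d-2$ and $a>0$, with $\mu^0$ bounded and data as in Corollary \ref{cor}. Choose $t_N\le\min(t_*,\ell)$ with $E_\ell(t_N)\le C(\omega_N(\ell)+\ell)$. By \eqref{weak} and Proposition \ref{key}, $\int\varphi\,d(\mu_N^{t_N}-\mu_N^0)=O(\ell)$ for $\varphi\in C_c^\infty$. Lemma \ref{trunc} then gives $F_N(X_N^{t_N},\mu^0)\to0$. So any convergence theorem for well-prepared data, such as that of \cite{nrs}, can be applied from the time $t_N\to0$.
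\end{remark}

\section{Proof of Proposition \ref{key}}\label{s3}

We divide lengths by $\ell$ and use the time $\tau=\ell^{d-s-2}t$. With $m=1/(N\ell^d)\le1$, the system becomes $\dot x_i=m\sum_{j\ne i}K(x_i-x_j)$. The measure $\nu=m\sum_i\delta_{x_i}$ has total mass $\ell^{-d}$, and $\nu^0(B(x,1))\le M$ for all $x$. Let $\omega=\ell^{s-d}\omega_N(\ell)\ge1$ and $\tau_*=c/\omega$. We must prove that
\begin{equation}\label{goal}
\sup_{\tau\le\tau_*}\sup_x\nu^\tau(B(x,1))\le C,\qquad\int_0^{\tau_*}\iint_{0<|x-y|\le1}|x-y|^{-s}\,d\nu^\tau d\nu^\tau\,d\tau\le C\ell^{-d}.
\end{equation}

\subsection{A corrected local mass}
For $0<\ep\le1$ let $\chi(x)=\exp(-\sqrt{1+\ep^2|x|^2})$. It satisfies
\begin{equation}\label{chi}
|\nab\chi|\le\ep\chi,\qquad|\nab^2\chi|\le2\ep^2\chi,\qquad\chi(x)\le e^{|x-y|}\chi(y).
\end{equation}
Fix $\kappa\ge1$. For numbers $c_i\le1$ and points $p_i\in\R^d$, set
\[
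q_i(y)=c_i-|y-p_i|^2,\qquad\psi=\max(0,q_1,\dots,q_N),\qquad\phi_i=c_i-2|x_i-p_i|^2 .
\]
With $w_i=m\chi(x_i)$, define
\begin{equation}\label{defL}
\cL(X_N)=\max_{c_i\le1,\ p_i\in\R^d}\Big\{\sum_iw_i(1+\phi_i)-\kappa\int\psi\chi\,dy\Big\}.
\end{equation}
This is the local mass plus the dual form of a barycentric transport cost to the densities bounded by $\kappa\chi$. We will only use the definition. The maximum is attained because $\psi\ge0$ and $\sum_iw_i\phi_i\to-\infty$ at infinity. The choice $c_i=0$, $p_i=x_i$ and the bound $\phi_i\le1$ give
\begin{equation}\label{comp}
\int\chi\,d\nu\le\cL\le2\int\chi\,d\nu .
\end{equation}

Consider a maximizer. Replacing $(c_i,p_i)$ by $(0,x_i)$ or by $(c_j,p_j)$ does not increase $\psi$. Hence $\phi_i\ge0$ and $\phi_i\ge c_j-2|x_i-p_j|^2$. It follows that
\begin{equation}\label{apriori}
0\le\phi_i\le c_i\le1,\qquad|x_i-p_i|\le1,\qquad|\phi_i-\phi_j|\le8|x_i-x_j|\ \text{ if }|x_i-x_j|\le2 .
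\end{equation}
In particular the maximizers are locally bounded, so $\cL$ is locally Lipschitz.

\begin{lem}[Rigidity]\label{rigid}
Assume that $e^4\sup_x\nu(B(x,3))<\kappa|B(0,1)|$. Then every maximizer satisfies
\begin{equation}\label{lip}
|p_i-p_j|\le2|x_i-x_j|.
\end{equation}
If $B$ is a closed ball of radius $r\le2$ and the points $p_i$ with $x_i\in B$ are not all equal, then
\begin{equation}\label{light}
\nu(B)\le C_d\,\kappa\,r .
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1:} {\it optimality conditions.} Let $\mathcal R$ be the set of families of functions $\rho_i\ge0$ such that $\sum_i\rho_i=\kappa\chi\mathbf 1_{\{\psi>0\}}$ and $\rho_i=0$ on $\{q_i<\psi\}$. It is convex and weak-$*$ compact. The sets $\{q_i=0\}$ are negligible. By dominated convergence, the one-sided derivative of the expression in \eqref{defL} in a direction $(\dot c,\dot p)$ is therefore the minimum over $\mathcal R$ of
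\[
\sum_i\Big(w_i-\int\rho_i\Big)\dot c_i+\sum_i\Big(4w_i(x_i-p_i)-2\int(y-p_i)\rho_i\Big)\cdot\dot p_i .
\]
This minimum is nonpositive on the cone of directions with $\dot c_i\le0$ whenever $c_i=1$. The compact convex set of coefficient vectors must then meet the polar cone, since otherwise we could separate them strictly. So there is one family in $\mathcal R$ with
\begin{equation}\label{kkt}
\int\rho_i\le w_i,\ \text{ with equality if }c_i<1,\qquad\int(y-p_i)\rho_i=2w_i(x_i-p_i).
\end{equation}
Each $\rho_i$ vanishes outside $B(p_i,1)\subset B(x_i,2)$.

Suppose that $c_k=1$ for some $k$. Then $\psi>0$ on $B(p_k,1)$, so
\[
\kappa\int_{B(p_k,1)}\chi\le\sum_{x_i\in B(p_k,3)}w_i .
\]
By \eqref{chi} this contradicts the hypothesis. Thus every $\rho_i$ has mass $w_i$ and barycenter $b_i=2x_i-p_i$.

{\bf Step 2:} {\it the Lipschitz bound.} The function $q_i-q_j$ is affine, with gradient $2(p_i-p_j)$, and it is nonnegative where $\rho_i>0$. Therefore
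\[
\frac1{w_i}\int|q_i-q_j|\rho_i=(q_i-q_j)(b_i)\le(q_i-q_j)(b_i)+(q_j-q_i)(b_j).
\]
The right-hand side equals
\[
2(p_i-p_j)\cdot(b_i-b_j)=4(p_i-p_j)\cdot(x_i-x_j)-2|p_i-p_j|^2 .
\]
This proves \eqref{lip}, and also
\begin{equation}\label{mean}
\int|q_i-q_j|\rho_i\le4w_i|p_i-p_j||x_i-x_j| .
\end{equation}

{\bf Step 3:} {\it confinement to a slab.} Among the points of $B$, choose $x_j$ and $x_k$ so that $\delta=|p_j-p_k|>0$ is maximal. Let $H$ be the hyperplane $\{q_j=q_k\}$, so that $|q_j-q_k|=2\delta\dist(\cdot,H)$. For $x_i\in B$, apply \eqref{mean} to the pairs $(i,j)$ and $(i,k)$ to get
\[
\int\dist(y,H)\,\rho_i\le8rw_i .
\]
Hence at least half the mass of $\rho_i$ lies in $S=\{\dist(\cdot,H)\le16r\}\cap B(x_0,4)$, where $x_0$ is the center of $B$. Summing over $i$ gives $\sum_{x_i\in B}w_i\le2\kappa\int_S\chi$. Since $|S|\le C_dr$, \eqref{light} follows from \eqref{chi}.
\end{proof}

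As a consequence, under the hypothesis of the lemma, for each $i$ we have
\begin{equation}\label{lightsum}
m\sum_{j:\ p_j\ne p_i,\ |x_i-x_j|\le2}|x_i-x_j|^{-s}\le C_\kappa\,\omega .
\end{equation}
Indeed, let $r_i$ be the smallest distance in this sum. For $r_i\le r\le2$, \eqref{light} gives $\nu(\bar B(x_i,r))\le C_d\kappa r$. In particular $r_i\ge m/(C_d\kappa)$. So the sum is at most
\[
2^{-s}\nu(\bar B(x_i,2))+s\int_{r_i}^2\nu(\bar B(x_i,r))\frac{dr}{r^{s+1}}\le C_\kappa\Big(1+\int_m^1r^{-s}dr\Big).
\]

\subsection{Evolution of the corrected mass}
The parameter $\ep$ will be fixed in Step 2, in terms of $\M$ only. Let
\[
S(\tau)=\sup_{x_0}\int\chi(x-x_0)\,d\nu^\tau(x).
\]
This function is continuous, and $S(0)\le S_0:=C_dM\ep^{-d}$. We take $\kappa=1+4e^8S_0/|B(0,1)|$ and work on an interval where $S\le3S_0$. There $\nu(B(x,3))\le3e^4S_0$, so Lemma \ref{rigid} applies to every translate of the configuration.

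{\bf Step 1:} {\it a moving frame.} Let $\vartheta$ be a smooth radial cutoff with $\mathbf 1_{B(0,1)}\le\vartheta\le\mathbf 1_{B(0,2)}$, and let $U=((1-\vartheta)K)*\nu$. Balls of radius $r\ge1$ have mass at most $C\min(r^d,\ell^{-d})$. The rescaled form of \eqref{strain} then gives
\begin{equation}\label{U}
\|\nab U\|_\infty\le C\omega .
\end{equation}
Let $\gamma(\tau)$ be the trajectory of $U$ starting from a point $x_0$. Set $y_i=x_i-\gamma$, $\chi_i=\chi(y_i)$ and $z_{ij}=x_i-x_j$.

The function $\cL(\tau)=\cL(y_1,\dots,y_N)$ is locally Lipschitz. At a time where it is differentiable, freezing a maximizer in \eqref{defL} gives a $C^1$ function that touches it from below. Hence, for almost every $\tau$,
\[
\cL'=m\sum_i\zeta_i\cdot\dot y_i,\qquad\zeta_i=(1+\phi_i)\nab\chi(y_i)+4\chi_i(p_i-y_i).
\]
Since $\vartheta K$ is odd, this reads
\begin{equation}\label{Lprime}
\cL'=\frac{m^2}2\sum_{i\ne j}(\zeta_i-\zeta_j)\cdot(\vartheta K)(z_{ij})+m\sum_i\zeta_i\cdot(U(x_i)-U(\gamma)).
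\end{equation}
We have $|\zeta_i|\le6\chi_i$, so by \eqref{U} the last sum is at most $C\omega m\sum_i\chi_i|y_i|$.

{\bf Step 2:} {\it the short-range term.} For $|z_{ij}|\le2$, \eqref{chi} and \eqref{apriori} give
\[
\zeta_i-\zeta_j=-4\chi_iz_{ij}+4\chi_i(p_i-p_j)+O(\ep\chi_i|z_{ij}|),
\]
with an absolute constant. Since $z\cdot K(z)=a|z|^{-s}$, \eqref{lip} yields
\[
\tfrac12(\zeta_i-\zeta_j)\cdot K(z_{ij})\le\chi_i|z_{ij}|^{-s}\big(-2a+C|\M|\ep+4|\M|\mathbf 1_{p_i\ne p_j}\big).
\]
Fix $\ep$ so that $C|\M|\ep\le a$. The pairs with $p_i\ne p_j$ are controlled by \eqref{lightsum}. We conclude that
\begin{equation}\label{diff}
\cL'+a\,m^2\sum_{i\ne j}\chi_i\,\vartheta(z_{ij})|z_{ij}|^{-s}\le C\omega\int(1+|x-\gamma|)\,\chi(x-\gamma)\,d\nu(x).
\end{equation}

{\bf Step 3:} {\it conclusion.} Unit balls have bounded mass, so the right-hand side of \eqref{diff} is at most $C\omega$. By \eqref{comp},
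\[
\int\chi(x-\gamma(\tau))\,d\nu^\tau\le\cL(\tau)\le2S_0+C\omega\tau .
\]
The map $x_0\mapsto\gamma(\tau)$ is onto, so $S(\tau)\le2S_0+C\omega\tau$. If $c$ is small, the bound $S\le3S_0$ therefore persists up to $\tau_*=c/\omega$. This is the first part of \eqref{goal}.

Now integrate \eqref{diff} over $\tau\in[0,\tau_*]$ and over $x_0\in\R^d$. By \eqref{U}, the Jacobian of $x_0\mapsto\gamma(\tau)$ is bounded above and below. Hence $\int\chi_i\,dx_0\ge1/C$, and the right-hand side contributes at most $C\omega\tau_*\nu(\R^d)$. Moreover $\cL(\tau_*)\ge0$, and $\int\cL(0)\,dx_0\le C\nu(\R^d)$ by \eqref{comp}. Since $\nu(\R^d)=\ell^{-d}$, the second part of \eqref{goal} follows. \qed

\section{Proof of Theorem \ref{th2}}\label{s4}

Here $d=2$ and $K(z)=\M z/|z|^2$, and we set $K(0)=0$. We use two classical facts (see \cite{yud} and \cite[Chapter 8]{ags}). For a bounded probability density $\nu$, the field $K*\nu$ is bounded and log-Lipschitz, with constants depending only on $\|\nu\|_\infty$ and $\M$. A bounded solution is the image of its initial datum under the flow of $u$.

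\subsection{The barycentric cost}
Let $\nu$ be a bounded probability density with finite second moment. Consider couplings $\pi=\frac1N\sum_i\delta_{x_i}\otimes\rho_i$ of $\mu_N$ and $\nu$, and set
\[
e=x-y,\qquad\xi(x_i)=x_i-\int y\,d\rho_i,\qquad\cD(X_N,\nu)=\min_\pi\int\big(|e|^2+|\xi(x)|^2\big)\,d\pi(x,y).
\]
The minimum is attained by weak compactness. By Jensen's inequality, $W_2^2\le\cD\le2W_2^2$.

Let $\pi$ be optimal, and write $\xi_i=\xi(x_i)$. Replace $(\rho_i,\rho_j)$ by $(\rho_i+\sigma(\rho_j-\rho_i),\ \rho_j+\sigma(\rho_i-\rho_j))$. The derivative of the cost at $\sigma=0^+$ is $\frac2N(|x_i-x_j|^2-|\xi_i-\xi_j|^2)$. Thus
\begin{equation}\label{xilip}
|\xi_i-\xi_j|\le|x_i-x_j| .
\end{equation}
This bound cancels the singularity of $K$, whatever the distances between the points.

\begin{lem}\label{cz}
Let $\Omega$ be a nondecreasing modulus of continuity of $v=K*\nu$, and let $\dot x$ denote the velocity \eqref{ode} of the point $x$. For optimal $\pi$,
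\[
I:=\int\xi\cdot(\dot x-v(y))\,d\pi\le C\|\nu\|_\infty\cD+C\int|\xi|\,\Omega(4|e|)\,d\pi .
\]
\end{lem}

\begin{proof}
Primes refer to a second copy of $\pi$. Let $z=x-x'$, $w=y-y'$ and $\lambda=\max(|e|,|e'|)$. Then $z-w=e-e'$ and
\[
I=\frac12\iint(\xi-\xi')\cdot(K(z)-K(w))\,d\pi\,d\pi' .
\]
By symmetry,
\begin{equation}\label{near}
\iint_{|w|\le4\lambda}\frac\lambda{|w|}\,d\pi\,d\pi'\le2\int|e|\int_{|w|\le4|e|}\frac{d\nu(y')}{|w|}\,d\pi\le C\|\nu\|_\infty\cD .
\end{equation}
On $\{|w|\le4\lambda\}$, \eqref{xilip} gives $|\xi-\xi'|\le|z|\le6\lambda$. The integrand of $I$ is therefore at most $C\lambda/|w|$ there, and \eqref{near} applies.

On $\{|w|>4\lambda\}$ we expand $K(z)-K(w)=\nab K(w)(e-e')+O(\lambda^2|w|^{-3})$. Let $h$ and $k$ be the densities of the $y$-marginals of $|\xi|\pi$ and $\xi\pi$. By the Cauchy--Schwarz inequality, $\|k\|_{L^2}^2\le\|h\|_{L^2}^2\le\|\nu\|_\infty\cD$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. By symmetry, the remainder contributes at most
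\[
C\int|e|^2\int_{|w|>4|e|}\frac{|\xi|+|\xi'|}{|w|^3}\,d\pi'\,d\pi\le C\int|e|\big(\|\nu\|_\infty|\xi|+\mathcal Mh(y)\big)\,d\pi\le C\|\nu\|_\infty\cD .
\]

Since $\nab K$ is even, the main term equals $\iint_{|w|>4\lambda}(\xi-\xi')\cdot\nab K(w)e\,d\pi\,d\pi'$. We enlarge its domain to $\{|w|>4|e|\}$. On the added region the integrand is at most $C\lambda/|w|$, which is again controlled by \eqref{near}. Let $T_r$ denote convolution with $\nab K\,\mathbf 1_{|w|>r}$. Integrating in $\pi'$ first, we are left with at most
\[
C\int|e|\Big(|\xi|\,|T_{4|e|}\nu(y)|+\sup_r|T_rk(y)|\Big)\,d\pi .
\]
The kernel $\nab K$ is homogeneous of degree $-2$, smooth away from $0$, and has mean zero on circles. Its maximal singular integral is thus bounded on $L^2$ \cite[Chapter II]{stein}, and the second term is at most $C\|\nu\|_\infty\cD$. Finally, $\nab(K*\eta_r)-\nab K\,\mathbf 1_{|w|>r}$ has an $L^1$ norm independent of $r$. Hence
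\[
|T_r\nu|\le C\|\nu\|_\infty+|\nab(v*\eta_r)|\le C\|\nu\|_\infty+C\,\Omega(r)/r,
\]
which bounds the first term.
\end{proof}

\subsection{Conclusion}
Let $\nu^0$ be a bounded probability density with finite second moment, and let $\nu^t$ be its image under the flow of $u$. Since $\dv u=2\pi a\mu\ge0$, we have $\|\nu^t\|_\infty\le\|\nu^0\|_\infty$. Let $\Omega$ be a common modulus of continuity of $u^t$ and $v^t=K*\nu^t$.

The function $\delta(t)=\cD(X_N^t,\nu^t)^{1/2}$ is positive and Lipschitz. To bound its derivative, we transport an optimal coupling by the two flows and use it as a competitor. Since $e-\xi$ has zero mean given $x$, for almost every $t$ we get
\[
\cD'\le2\int(e+\xi)\cdot(\dot x-u(y))\,d\pi=4I+4\int\xi\cdot(v-u)(y)\,d\pi+2\int(e-\xi)\cdot(u(x)-u(y))\,d\pi .
\]
By Lemma \ref{cz},
\begin{equation}\label{deltaprime}
\delta'\le C\delta+C\|\Omega(4|e|)\|_{L^2(\pi)}+2\|K*(\nu^t-\mu^t)\|_\infty .
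\end{equation}
We may always take $\Omega(r)=Cr(1+\log_+\frac1r)$. Since $r\log_+\frac1r\le r\log_+\frac1\delta+\delta$, the middle term is at most $C\delta(1+\log_+\frac1\delta)$.

If $\mu^0$ has a finite second moment, take $\nu=\mu$. Integrating \eqref{deltaprime} gives the stated estimate with $\theta=e^{-CT}$. If $u$ is Lipschitz we take $\Omega(r)=Cr$, and get $\theta=1$.

Now assume only that $\mu_N^0\wto\mu^0$. Take $\ell\to0$ as in \eqref{auto} and $\nu^0=\mu_N^0*\eta_\ell$. These densities are compactly supported and bounded uniformly in $N$. They converge weakly to $\mu^0$, and $\delta(0)\le\sqrt2\,\ell$. The flow of $u$ is continuous, so $\nu^t\wto\mu^t$. The kernel $K$ is the sum of a bounded Lipschitz function and a function of arbitrarily small $L^1$ norm. Hence the last term of \eqref{deltaprime} is bounded and tends to $0$ for each $t$. Osgood's lemma gives $\delta(t)\to0$, and so $\mu_N^t\wto\mu^t$. \qed

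\section{Proof of Theorem \ref{th3}}\label{s5}

{\bf Step 1:} {\it the configurations.} As $\J$ is antisymmetric, there is an orthogonal splitting $x=(x',x'')\in\R^2\times\R^{d-2}$ such that the rotations of $x'$ commute with $\M$. Let $\mu^0\in C_c^\infty$ be a probability density that is invariant under these rotations and vanishes near $\{x'=0\}$. Its image $\sigma$ under $x\mapsto(|x'|,x'')$ is a bounded density with compact support in $(0,\infty)\times\R^{d-2}$.

For large $k$ let $\ell=k^{-1/(d-1)}$. We choose $k$ points of $c\ell\,\mathbb Z^{d-1}$, in a fixed compact subset of this half-space, whose empirical measures converge to $\sigma$. To do so, cover the support by small cubes $Q$, select $k\sigma(Q)$ lattice points in each up to rounding, and let the cubes shrink slowly. This is possible if $c$ is small in terms of $\|\sigma\|_\infty$.

Each chosen point corresponds to a circle in $\R^d$. On each circle we place the vertices of a regular $n$-gon, where, for a fixed $\lambda>0$,
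\[
n=\lceil(\lambda k)^{\frac1{s-1}}\rceil\ \text{ if }s>1,\qquad n=\lceil e^{\lambda k}\rceil\ \text{ if }s=1 .
\]
Then $N=nk$ and $\mu_N^0\wto\mu^0$. Moreover $N\ell^d=n\ell\to\infty$, because $s<d$. A ball of radius $\ell$ meets a bounded number of circles, and contains at most $Cn\ell$ points of each. So \eqref{meso} holds with $M$ independent of $\lambda$. From \eqref{ellN} we find $(\ell/\ell_N)^{s(d-1)}\to\lambda$. Thus $\ell\le\delta\ell_N$ for large $k$ if $\lambda$ is small.

For a vertex $x_i$ of a regular $n$-gon of radius $r$, the sum over the other vertices satisfies
\begin{equation}\label{ring}
\frac1N\sum_{j}|x_i-x_j|^{-s}=\frac1N\sum_{j=1}^{n-1}\Big(2r\sin\frac{\pi j}n\Big)^{-s}\asymp\lambda\,r^{-s}.
\end{equation}
Points on different circles are at distance at least $c\ell$, so their energy is bounded thanks to \eqref{meso}. Hence the total energy is bounded at $t=0$, and therefore at all times. It follows that
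\[
\frac d{dt}\int|x|^2d\mu_N^t=a\iint_{\triangle^c}|x-y|^{-s}\,d\mu_N^t\,d\mu_N^t\le C,
\]
so the second moments are bounded on $[0,T]$. By uniqueness for \eqref{ode}, each polygon remains an orbit of the rotation of angle $2\pi/n$.

{\bf Step 2:} {\it the excess expansion.} Let $\langle x\rangle=\sqrt{1+|x|^2}$, $\beta=a/(2|\M|)\le\frac12$ and $\varphi(x)=\langle x\rangle^{2-\beta}$. Then
\[
\nab^2\varphi(x)=(2-\beta)\langle x\rangle^{-\beta}\Big(I-\beta\frac{x\otimes x}{\langle x\rangle^2}\Big),\qquad\nab^2\varphi(x)z\cdot\M z\ge\frac a2\langle x\rangle^{-\beta}|z|^2 .
\]
So $P(x,y)=\frac12(\nab\varphi(x)-\nab\varphi(y))\cdot K(x-y)$ satisfies
\begin{equation}\label{P}
\frac a4\max(\langle x\rangle,\langle y\rangle)^{-\beta}|x-y|^{-s}\le P(x,y)\le C|x-y|^{-s}.
\end{equation}

Suppose that, along a subsequence, $\mu_N^t\wto\mu^t$ for all $t\in[0,T]$, where $\mu$ is a bounded solution. The second moments are bounded and $\varphi$ is subquadratic, so $\int\varphi\,d\mu_N^t\to\int\varphi\,d\mu^t<\infty$. The functions $\varphi\,\vartheta(\cdot/R)$ have uniformly bounded Hessians, so \eqref{weak} extends to $\varphi$ by dominated convergence. Using \eqref{weak} for both $\mu_N$ and $\mu$, we obtain
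\begin{equation}\label{contra}
\lim_{N\to\infty}\int_0^T\iint_{\triangle^c}P\,d\mu_N^t\,d\mu_N^t\,dt=\int_0^T\iint P\,d\mu^t\,d\mu^t\,dt<\infty .
\end{equation}

The pairs of points in the same polygon have total mass $1/k\to0$. The remaining part of $\mu_N^t\otimes\mu_N^t$ therefore converges weakly to $\mu^t\otimes\mu^t$. The function $P$, extended by $0$ on $\triangle$, is nonnegative and lower semicontinuous. By Fatou's lemma, these remaining pairs alone contribute, in the limit, at least the right-hand side of \eqref{contra}.

By \eqref{ring} and \eqref{P}, the pairs in the same polygon contribute at least
\[
c\lambda\int_0^T\int\langle x\rangle^{-\beta-s}\,d\mu_N^t\,dt .
\]
This is bounded below by a positive constant, since the second moments are bounded. We have reached a contradiction with \eqref{contra}. \qed

\begin{thebibliography}{99}
\bibitem{ags} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
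\bibitem{bo} R. Berman, M. \"Onnheim, Propagation of chaos for a class of first order models with singular mean field interactions, \emph{SIAM J. Math. Anal.} 51 (2019).
\bibitem{cfp} J. A. Carrillo, L. C. F. Ferreira, J. C. Precioso, A mass-transportation approach to a one dimensional fluid mechanics model with nonlocal velocity, \emph{Adv. Math.} 231 (2012).
\bibitem{cj} Y.-P. Choi, I.-J. Jeong, Classical solutions for fractional porous medium flow, \emph{Nonlinear Anal.} 210 (2021).
\bibitem{cet} P. Constantin, W. E, E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).
\bibitem{dob} R. L. Dobrushin, Vlasov equations, \emph{Funct. Anal. Appl.} 13 (1979).
\bibitem{du} M. Duerinckx, Mean-field limits for some Riesz interaction gradient flows, \emph{SIAM J. Math. Anal.} 48 (2016).
\bibitem{gj} N. Gozlan, N. Juillet, On a mixture of Brenier and Strassen theorems, \emph{Proc. Lond. Math. Soc.} 120 (2020).
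\bibitem{grst} N. Gozlan, C. Roberto, P.-M. Samson, P. Tetali, Kantorovich duality for general transport costs and applications, \emph{J. Funct. Anal.} 273 (2017).
\bibitem{hau} M. Hauray, Wasserstein distances for vortices approximation of Euler-type equations, \emph{Math. Models Methods Appl. Sci.} 19 (2009).
\bibitem{hrs1} E. Hess-Childs, M. Rosenzweig, S. Serfaty, A sharp commutator estimate for all Riesz modulated energies, arXiv:2511.13461.
\bibitem{hrs2} E. Hess-Childs, M. Rosenzweig, S. Serfaty, Another look at regularity in transport-commutator estimates, arXiv:2601.02326.
\bibitem{jqwz} N. Jiang, Z. Qiao, J. Wu, J. Zhang, Quantitative mean-field limits for repulsive Coulomb flows at bounded density and Riesz weak--strong stability, arXiv:2608.16655.
\bibitem{nrs} Q. H. Nguyen, M. Rosenzweig, S. Serfaty, Mean-field limits of Riesz-type singular flows, \emph{Ars Inven. Anal.} (2022), arXiv:2107.02592.
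\bibitem{ns} Q. H. Nguyen, S. Serfaty, Singular mean-field limits via a multiscale mollification metric, arXiv:2607.10686.
\bibitem{ros1} M. Rosenzweig, Mean-field convergence of point vortices to the incompressible Euler equation with vorticity in $L^\infty$, \emph{Arch. Ration. Mech. Anal.} 243 (2022).
\bibitem{ros2} M. Rosenzweig, The mean-field approximation for higher-dimensional Coulomb flows in the scaling-critical $L^\infty$ space, \emph{Nonlinearity} 35 (2022).
\bibitem{rs} M. Rosenzweig, S. Serfaty, Sharp commutator estimates of all order for Coulomb and Riesz modulated energies, arXiv:2407.15650.
\bibitem{sch} S. Schochet, The point-vortex method for periodic weak solutions of the 2-D Euler equations, \emph{Comm. Pure Appl. Math.} 49 (1996).
\bibitem{ser} S. Serfaty, Mean field limit for Coulomb-type flows (appendix with M. Duerinckx), \emph{Duke Math. J.} 169 (2020), arXiv:1803.08345.
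\bibitem{sv} S. Serfaty, J. L. V\'azquez, A mean field equation as limit of nonlinear diffusions with fractional Laplacian operators, \emph{Calc. Var. Partial Differential Equations} 49 (2014).
\bibitem{stein} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
\bibitem{yud} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963).
\end{thebibliography}

\end{document}
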